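\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[The $\Lambda(4)$ constant of polynomial values]{The $\Lambda(4)$ Constant of the Values of a Polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract} We prove that the first $N$ values of any non-linear integer polynomial have $\Lambda(4)$ constant $O((\log N)^{1/4})$, and that for fixed $\gamma<1$ its values on $(N,N+N^\gamma]$ have bounded $\Lambda(4)$ constant.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Rudin \cite{Rudin} asked in 1960 whether the squares form a $\Lambda(q)$ set for $2<q<4$, that is, whether the $L^q$ and $L^2$ norms are comparable for trigonometric polynomials with square frequencies. We are concerned here with the exponent $q=4$. Write $e(\alpha)=e^{2\pi i\alpha}$, and for a finite set of integers $\mathcal A$ let $B(\mathcal A)$ be the least non-negative number such that
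\begin{equation}\label{1.1} \int_0^1\Big|\sum_{m\in\mathcal A}c_me(m\alpha)\Big|^4d\alpha\le B(\mathcal A)\Big(\sum_{m\in\mathcal A}|c_m|^2\Big)^2 \end{equation}
for all complex $c_m$. The $\Lambda(4)$ constant of $\mathcal A$ is $B(\mathcal A)^{1/4}$.

Let $P$ be a polynomial of degree $k\ge2$ with integer coefficients, and put $B_P(N)=B(\{P(1),\dots,P(N)\})$. The integral in \eqref{1.1} equals $\sum_h|\sum_{m-m'=h}c_m\overline{c_{m'}}|^2$, and $P(x)-P(y)=h$ forces $x-y$ to divide $h$. Cauchy's inequality and the divisor bound therefore give, for large $N$,
\begin{equation}\label{1.2} B_P(N)\le\exp\Big(O\Big(\frac{\log N}{\log\log N}\Big)\Big). \end{equation}

For the squares, taking every $c_m=1$ shows that $B_P(N)\gg\log N$, and Bourgain \cite{Bourgain} conjectured that a power of $\log N$ is also an upper bound. This was proved in December 2026. Lewko \cite{Lewko} obtained $B_P(N)\ll(\log N)^2$ for the squares by means of quadratic characters, and $B_P(N)\ll\log N$ from the Riemann Hypothesis for Dirichlet $L$-functions. The sharp bound is also proved by Demeter \cite{Demeter} and in \cite{Fourth}.

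For $k\ge3$ one expects $B_P(N)$ to be bounded. Vasilyev \cite{Vasilyev} proved the corresponding inequality for coefficients of non-increasing modulus. For arbitrary coefficients and a general polynomial, however, we know of no published improvement on \eqref{1.2}. Our first result proves the analogue of Bourgain's conjecture for every polynomial.

\begin{theorem} Let $P\in\mathbb Z[x]$ have degree at least $2$. We have, for $N\ge2$ and any complex numbers $a_n$,
\begin{equation}\label{1.3} \int_0^1\Big|\sum_{1\le n\le N}a_ne(\alpha P(n))\Big|^4d\alpha\ll_P(\log N)\Big(\sum_{1\le n\le N}|a_n|^2\Big)^2. \end{equation}
\end{theorem}

The squares show that in this generality $\log N$ is best possible.

Following Serre \cite[Chapter 9]{Serre}, we call a set of integers \emph{thin} if all but finitely many of its elements lie in a finite union of sets $\psi(C(\mathbb Q))$. Here $C$ is a smooth, projective, geometrically irreducible curve over $\mathbb Q$, and $\psi\in\mathbb Q(C)$ has degree at least $2$. The exceptional integers in Hilbert's irreducibility theorem form such a set.

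\begin{corollary} Let $\mathcal T$ be a thin set of integers. We have, for $N\ge2$,
\begin{equation}\label{1.4} B(\mathcal T\cap[-N,N])\ll_{\mathcal T}\log N, \end{equation}
and for any subsets $\mathcal A$ and $\mathcal A'$ of $\mathcal T\cap[-N,N]$,
\begin{equation}\label{1.5} |\mathcal A+\mathcal A'|\gg_{\mathcal T}\frac{|\mathcal A|\,|\mathcal A'|}{\log N}. \end{equation}
\end{corollary}

We deduce Theorem 1 from our main theorem, which improves as the interval of summation gets shorter.

\begin{theorem} Let $P\in\mathbb Z[x]$ have degree at least $2$. We have, for $N\ge2$, $1\le H\le N$ and any complex numbers $a_n$,
\begin{equation}\label{1.6} \int_0^1\Big|\sum_{N<n\le N+H}a_ne(\alpha P(n))\Big|^4d\alpha\ll_P\frac{\log N}{\log(2N/H)}\Big(\sum_{N<n\le N+H}|a_n|^2\Big)^2. \end{equation}
\end{theorem}

When $H=N^\gamma$ with $0<\gamma<1$, the ratio of logarithms is at most $1/(1-\gamma)$. A bound independent of $N$ in this range was conjectured for the squares, see Cilleruelo and Granville \cite{CG}; that case is treated in \cite{Gabdullin} and \cite{Fourth}. For the cubes, Gabdullin and Konyagin \cite{GK} obtained such a bound for $\gamma<2/3$.

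To prove Theorem 2 we estimate in two ways the average of $\log\gcd(x-y,x'-y')$ over the solutions of
\begin{equation}\label{1.7} P(x)-P(y)=P(x')-P(y'). \end{equation}
If the common value of the two sides is fixed, the sum is a quadratic form, which we diagonalize as in Selberg's sieve \cite{Selberg} to get a lower bound. If instead $P(x)-P(x')$ is fixed, the greatest common divisor measures how close two integer points on a plane curve are $p$-adically, and an interpolation determinant gives an upper bound. Both bounds have the leading term $\frac1k\log N$. Their secondary terms are inconsistent unless the trivial solutions carry enough of the total weight.

Counting solutions with a logarithmic weight formed from prime powers is an idea we take from Demeter's work on the squares \cite{Demeter}. Our lower bound is related to an argument of Cilleruelo and C\'ordoba \cite{CC}. The upper bound uses the determinant method of Bombieri and Pila \cite{BP} and Heath-Brown \cite{HB}, with all primes used at once as in Salberger \cite{Salberger}. It may be viewed as an explicit relative of Mumford's inequality \cite{Mumford}.

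No hypothesis on $L$-functions is needed. We do not prove that $B_P(N)$ is bounded for $k\ge3$, and we do not answer Rudin's original question.

{\it Notation.} Throughout, $p$ is a prime and $v_p$ is the $p$-adic valuation, with $v_p(p)=1$ and $v_p(0)=\infty$. We write $v$ for $v_p$ when $p$ is fixed. Norms $\|F\|_q$ are taken on $[0,1]$. Implied constants depend at most on $P$, or on $\mathcal T$ in the proof of Corollary 1.

\section{Lemmas}

The first lemma contains standard properties of $B(\mathcal A)$.

\begin{lemma} The quantity $B(\mathcal A)$ is non-decreasing in $\mathcal A$, is at most $|\mathcal A|$, and is unchanged when $\mathcal A$ is multiplied by a non-zero integer. We have
\begin{equation}\label{2.1} B(\mathcal A_1\cup\dots\cup\mathcal A_r)\le r^2\max_iB(\mathcal A_i) \end{equation}
and
\begin{equation}\label{2.2} B(\mathcal A)\ll1+\max_{j\ge0}B\big(\{m\in\mathcal A:2^j\le|m|<2^{j+1}\}\big). \end{equation}
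\end{lemma}

\noindent{\it Proof.} The first assertions are immediate, and \eqref{2.1} follows from the triangle inequality in $L^4$ and Cauchy's inequality. In proving \eqref{2.2} we may therefore suppose that $\mathcal A$ consists of positive integers and meets $[2^j,2^{j+1})$ only for $j$ of one parity. We may also suppose that $c_m\ge0$.

Let $F$ be the sum in \eqref{1.1}, and $F_j$ its part with $2^j\le m<2^{j+1}$. If $m_1+m_2=m_3+m_4$ and the largest of the four numbers is in the $j$th block, then each side has a term in that block, since two numbers from earlier blocks have sum less than $2^j$. Hence
\[ \|F\|_4^4\le4\sum_j\int_0^1|F_j|^2|F|^2\,d\alpha\le4\|F\|_4^2\sum_j\|F_j\|_4^2, \]
and \eqref{2.2} follows.

\medskip
For the rest of this section $P$ is monic. The greatest common divisor mentioned in the introduction has to be modified at primes dividing values of $P'$. Write
\[ P(x+Z)=P(x)+\sum_{l=1}^kP_l(x)Z^l, \]
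so that $P_l\in\mathbb Z[x]$, $P_1=P'$ and $P_k=1$. Fix $p$, and for an integer $x$ and real $s\ge0$ let
\begin{equation}\label{2.3} \tau_x(s)=\min_{1\le l\le k}\big(v(P_l(x))+ls\big). \end{equation}
This is an increasing, piecewise linear bijection of $[0,\infty)$, and we denote its inverse by $\sigma_x(t)$. Let $d_x(t)$ be the least $l$ attaining the minimum in \eqref{2.3} at $s=\sigma_x(t)$. The right derivative of $\sigma_x$ at $t$ is then $1/d_x(t)$. For integers $x\ne y$ we define
\begin{equation}\label{2.4} \eta_p(x,y;t)=\begin{cases}1/d_x(t)&\text{if }\sigma_x(t)<v(x-y),\\0&\text{otherwise.}\end{cases} \end{equation}

\begin{lemma} For integers $x\ne y$ we have
\begin{equation}\label{2.5} \tau_x(s)=\tau_y(s)\qquad\text{for }0\le s\le v(x-y), \end{equation}
and
\begin{equation}\label{2.6} \int_0^\infty\eta_p(x,y;t)\,dt=v(x-y). \end{equation}
The integrand in \eqref{2.6} vanishes for $t\ge v(P(x)-P(y))$. If $P'(x)\ne0$, then $d_x(t)=1$ for large $t$, and
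\begin{equation}\label{2.7} \int_0^\infty\Big(1-\frac1{d_x(t)}\Big)dt=v(P'(x)). \end{equation}
\end{lemma}

\noindent{\it Proof.} Since $P_l(y)=\sum_{j\ge l}\binom jlP_j(x)(y-x)^{j-l}$, we have $v(P_l(y))+ls\ge\tau_x(s)$ when $s\le v(x-y)$. Thus $\tau_y(s)\ge\tau_x(s)$, and \eqref{2.5} follows by symmetry.

The function $\eta_p(x,y;t)$ is the right derivative of $\sigma_x$ for $t<\tau_x(v(x-y))$ and is zero afterwards. This gives \eqref{2.6}. It also gives the vanishing, because $P(y)-P(x)=\sum_lP_l(x)(y-x)^l$ has valuation at least $\tau_x(v(x-y))$.

Finally, if $P'(x)\ne0$ then $\tau_x(s)=v(P'(x))+s$ for large $s$. Hence $t-\sigma_x(t)=v(P'(x))$ for large $t$, which is \eqref{2.7}.

\medskip
For integers $x\ne y$ and $x'\ne y'$ we now put
\begin{equation}\label{2.8} \Gamma(x,y;x',y')=\sum_p\log p\int_0^\infty\eta_p(x,y;t)\,\eta_p(x',y';t)\,dt. \end{equation}
A prime not dividing $P'(x)P'(x')$ contributes the same amount to $\Gamma$ as it does to $\log\gcd(x-y,x'-y')$. Since $0\le\eta_p\le1$, we see from \eqref{2.6} that
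\begin{equation}\label{2.9} 0\le\Gamma(x,y;x',y')\le\log|x-y|. \end{equation}

\begin{lemma} There are $0<\kappa<1$ and $N_0\ge2$, depending only on $P$, with the following property. For $N\ge N_0$, the polynomial $P$ is injective on the complex disc $|z-N|\le\kappa N$ and satisfies there
\begin{equation}\label{2.10} |P'(z)-kN^{k-1}|\le\tfrac12kN^{k-1}. \end{equation}
The inverse function $g(T)$ is holomorphic for $|T-P(N)|<\kappa N^k$, and $|g(T)|\le2N$.
\end{lemma}

\noindent{\it Proof.} As $N\to\infty$ we have $N^{1-k}P'(Nz)\to kz^{k-1}$ uniformly for $|z|\le2$, which gives \eqref{2.10} for suitable $\kappa$ and $N_0$. Integrating along a segment, we find $|P(z)-P(z')|\ge N^{k-1}|z-z'|$ in the disc. So $P$ is injective there, and by Rouch\'e's theorem it takes every value $T$ with $|T-P(N)|<\kappa N^k$.

\medskip
Let $C_h$ be the curve $P(X)-P(Y)=h$. Let $\mathcal E$ be the set of numbers $P(z)-P(z')$, where $z$ and $z'$ run over the complex zeros of $P'$. Then $0\in\mathcal E$ and $|\mathcal E|\le k^2$.

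\begin{lemma} Suppose that $h\notin\mathcal E$. Let $Q_i$ be finitely many distinct points of $C_h$, let $m_i$ be positive integers with sum $M$, and let $D\ge M/k+k$ be an integer. Then there is a complex linear combination of the monomials
\begin{equation}\label{2.11} X^aY^b,\qquad a\ge0,\quad0\le b<k,\quad a+b\le D, \end{equation}
whose first $m_i$ Taylor coefficients at $Q_i$, in a local parameter on $C_h$, take prescribed values for every $i$.
\end{lemma}

\noindent{\it Proof.} The curve has no affine singular point since $h\notin\mathcal E$, and none at infinity since $X^k-Y^k$ has distinct linear factors. Its closure is thus a smooth plane curve of degree $k$, with canonical divisor of degree $k(k-3)$. As $kD-M>k(k-3)$, the Riemann--Roch theorem shows that the divisor $\sum m_iQ_i$ imposes $M$ independent conditions on the sections of $\mathcal O(D)$. Every such section is given by a polynomial of degree at most $D$. (For these two facts see \cite[Theorem IV.1.3 and Exercise III.5.5]{Hartshorne}.) The equation of the curve lets us eliminate $Y^k$ without raising the degree, so the monomials \eqref{2.11} suffice.

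\section{Proof of Theorem 1}

In this section we assume Theorem 2. Since $P$ takes each value at most $k$ times, \eqref{1.3} is equivalent to $B_P(N)\ll\log N$, and \eqref{1.6} is equivalent to
\begin{equation}\label{3.1} B\big(\{P(n):N<n\le N+H\}\big)\ll\frac{\log N}{\log(2N/H)}. \end{equation}
When $j$ is large, the integers $1\le n\le N$ with $2^j\le|P(n)|<2^{j+1}$ lie in an interval $(N',2N']$ with $2\le N'\le N$. By \eqref{3.1} their values form a set with $B\ll\log N$. For bounded $j$ there are only $O(1)$ values. Theorem 1 now follows from \eqref{2.2}.

We turn to Corollary 1. By \eqref{2.1} it is enough to prove \eqref{1.4} for a single infinite set $\mathcal T=\psi(C(\mathbb Q))\cap\mathbb Z$. Siegel's theorem on integral points \cite[Chapter 7]{Serre} tells us that $C$ has genus $0$ and that $\psi$ has at most two distinct poles. Since $C$ has rational points, it is the projective line.

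If there is one pole, it is rational and we place it at infinity, so that $\psi\in\mathbb Q[z]$. The rational numbers $z$ with $\psi(z)\in\mathbb Z$ have a common denominator $q$. Choose a positive integer $c$ such that $P(x)=c\psi(x/q)$ has integer coefficients. Then $c\mathcal T\subset P(\mathbb Z)$, and \eqref{1.4} follows from Lemma 1 and Theorem 1, applied to $P(x)$ and $P(-x)$.

If there are two poles, they are defined over a field $K$ of degree at most $2$. In a suitable coordinate over $K$ we have $\psi(z)=\sum_{l=-b}^ac_lz^l$ with $a,b\ge1$ and $c_ac_{-b}\ne0$. If $z\in K$ and $\psi(z)\in\mathbb Z$, then $qz$ and $q/z$ are algebraic integers for a fixed positive integer $q$, so $z$ generates one of finitely many fractional ideals. As $\mathcal T$ is infinite, $K$ must be real quadratic, and $z=z_0\varepsilon^n$ with $z_0$ in a finite set and $\varepsilon>1$ the fundamental unit. Now $|\psi(z_0\varepsilon^n)|$ has order $\varepsilon^{an}$ as $n\to\infty$ and order $\varepsilon^{-bn}$ as $n\to-\infty$. Hence $\mathcal T$ has $O(1)$ elements in each dyadic range, and \eqref{2.2} gives \eqref{1.4}.

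For \eqref{1.5}, let $F$ and $G$ be the sums of $e(m\alpha)$ over $\mathcal A$ and $\mathcal A'$. By Cauchy's inequality and \eqref{1.4},
\[ |\mathcal A|^2|\mathcal A'|^2\le|\mathcal A+\mathcal A'|\,\|FG\|_2^2\le|\mathcal A+\mathcal A'|\,\|F\|_4^2\|G\|_4^2\ll|\mathcal A+\mathcal A'|\,|\mathcal A|\,|\mathcal A'|\log N. \]

\section{Starting the proof of Theorem 2}

We have to prove \eqref{3.1}. After changing the sign of $P$ if necessary, its leading coefficient $c$ is positive, and $c^{k-1}P(x)=\widetilde P(cx)$ for a monic $\widetilde P\in\mathbb Z[x]$. By Lemma 1 we may therefore assume that $P$ is monic. The right-hand side of \eqref{3.1} is at least $\frac12$, so we may also assume that $N\ge N_0$.

Let $\delta\le\kappa/(12k)$ be a positive constant depending only on $P$, to be chosen in Section 8. It is enough to show that
\begin{equation}\label{4.1} B\big(\{P(n):N<n\le N+H\}\big)\ll1+\frac{\log N}{\log(N/H)}\qquad\text{for }0<H\le\delta N. \end{equation}
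Indeed, this gives \eqref{3.1} for $1\le H\le\delta N$. For larger $H$ we divide the interval into at most $1+1/\delta$ pieces of length at most $\delta N$ and use \eqref{2.1}. The implied constants from here through Section 7 do not depend on $\delta$.

The variables $x,y,x',y'$ will run over the integers in $I=(N,N+H]$. By \eqref{2.10}, $P$ is strictly increasing on $I$, and
\begin{equation}\label{4.2} |P(x)-P(y)|\le2kN^{k-1}|x-y|,\qquad0<P(x)-P(N)\le\tfrac18\kappa N^k. \end{equation}
Put $\lambda(h)=\log(N^k/|h|)$. If $h=P(x)-P(y)\ne0$, then \eqref{4.2} gives
\begin{equation}\label{4.3} 0<\log\frac NH-\log2k\le\lambda(h)\le k\log N. \end{equation}

Replacing $a_n$ by $|a_n|$ can only increase the integral in \eqref{1.6}, so we suppose that $a_n\ge0$ and $\sum_{n\in I}a_n^2=1$. Let
\[ r(h)=\sum_{P(x)-P(y)=h}a_xa_y. \]
By Cauchy's inequality $r(h)\le1$, and the integral in \eqref{1.6} equals $\sum_hr(h)^2$.

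We call a solution of \eqref{1.7} trivial if $x=y$ (so that $x'=y'$) or $x=x'$ (so that $y=y'$), and write $\sum^*$ for a sum over the other solutions. Define
\begin{equation}\label{4.4}\begin{split} E&=\sideset{}{^*}\sum a_xa_ya_{x'}a_{y'},\\ L&=\sideset{}{^*}\sum a_xa_ya_{x'}a_{y'}\,\lambda\big(P(x)-P(y)\big),\\ S&=\sideset{}{^*}\sum a_xa_ya_{x'}a_{y'}\,\Gamma(x,y;x',y'). \end{split}\end{equation}
Each kind of trivial solution has total weight $1$, and therefore
\begin{equation}\label{4.5} \sum_hr(h)^2\le E+2. \end{equation}
Interchanging $y$ and $x'$ permutes the non-trivial solutions and preserves their weights. Hence we also have
\begin{equation}\label{4.6}\begin{split} L&=\sideset{}{^*}\sum a_xa_ya_{x'}a_{y'}\,\lambda\big(P(x)-P(x')\big),\\ S&=\sideset{}{^*}\sum a_xa_ya_{x'}a_{y'}\,\Gamma(x,x';y,y'). \end{split}\end{equation}

We shall bound $S$ from below using \eqref{4.4} and from above using \eqref{4.6}. In both arguments we fix $h\ne0$ with $r(h)>0$, and list as $(x_i,y_i)$ the integer points of $C_h$ in $I\times I$ for which $w_i=a_{x_i}a_{y_i}$ is positive. The dependence of this list on $h$ is suppressed. We have
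\begin{equation}\label{4.7} \sum_iw_i=r(h),\qquad\sum_{h\ne0}\sum_iw_i^2\le1,\qquad\sum_{h\ne0}\sum_{i\ne j}w_iw_j=E, \end{equation}
where sums over $i\ne j$ are over ordered pairs.

\section{The lower bound for $S$}

\begin{theorem} We have
\begin{equation}\label{5.1} S\ge\frac1kE\log N-\frac{2k-1}{k^2}L-O(E+\log N). \end{equation}
\end{theorem}

\noindent{\it Proof.} Fix $h\ne0$, and let $W_p(t)=\sum_iw_i\eta_p(x_i,y_i;t)$. By Lemma 2 this vanishes for $t\ge v_p(h)$. Thus \eqref{2.8} gives the diagonalization
\begin{equation}\label{5.2} \sum_{i,j}w_iw_j\Gamma(x_i,y_i;x_j,y_j)=\sum_{p\mid h}\log p\int_0^{v_p(h)}W_p(t)^2\,dt. \end{equation}
We insert the inequality $W_p(t)^2\ge2r(h)W_p(t)/k-r(h)^2/k^2$ and use \eqref{2.6}. This shows that \eqref{5.2} is at least
\[ \frac2kr(h)\sum_iw_i\log|x_i-y_i|-\frac1{k^2}r(h)^2\log|h|. \]
Here $\log|h|=k\log N-\lambda(h)$, while \eqref{4.2} gives $\log|x_i-y_i|\ge\log N-\lambda(h)-\log2k$. Consequently
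\begin{equation}\label{5.3} \sum_{i,j}w_iw_j\Gamma(x_i,y_i;x_j,y_j)\ge\sum_{i,j}w_iw_j\Big(\frac1k\log N-\frac{2k-1}{k^2}\lambda(h)-\frac2k\log2k\Big). \end{equation}
By \eqref{2.9} and \eqref{4.3}, the terms with $i=j$ contribute $O(\log N\sum_iw_i^2)$ to each side. We remove them and sum over $h$, and \eqref{5.1} follows from \eqref{4.4} and \eqref{4.7}.

\section{The determinant $\Delta$}

Again fix $h\ne0$, and put $n_i=P(x_i)$. The $n_i$ are distinct, as are the $x_i$ and the $y_i$. Since $P'(x_i)P'(y_i)\ne0$, there are unique power series $X_i,Y_i\in\mathbb Q[[T-n_i]]$, with constant terms $x_i$ and $y_i$, such that
\[ P(X_i)=T,\qquad P(Y_i)=T-h. \]
Let $m_i$ be positive integers with sum $M$, and let $f_1,\dots,f_M\in\mathbb Z[X,Y]$. Form the $M\times M$ matrix whose $\mu$th row lists, for each $i$, the coefficients of $(T-n_i)^l$ in $f_\mu(X_i,Y_i)$ for $0\le l<m_i$. Its determinant $\Delta$ is a rational number.

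\begin{theorem} If $\Delta\ne0$, we have
\begin{equation}\label{6.1} 2\log|\Delta|\ge\sum_{i\ne j}m_im_j\Gamma(x_i,x_j;y_i,y_j)-\sum_im_i^2\log|P'(x_i)P'(y_i)|-C_0M, \end{equation}
where $C_0$ depends on $P$ and the points, but not on the $m_i$ or the $f_\mu$.
\end{theorem}

\noindent{\it Proof.} We fix $p$ and bound $v(\Delta)$ from below. Say that $i$ and $j$ are equivalent at level $t\ge0$ if
\begin{equation}\label{6.2} v(x_i-x_j)>\sigma_{x_i}(t)\quad\text{and}\quad v(y_i-y_j)>\sigma_{y_i}(t). \end{equation}
By \eqref{2.5}, the values of $\sigma_{x_i}(t)$, $\sigma_{y_i}(t)$, $d_{x_i}(t)$ and $d_{y_i}(t)$ are then the same for $j$ as for $i$. It follows that \eqref{6.2} is an equivalence relation, and it becomes finer as $t$ increases.

Choose rational numbers $0=t_0<\dots<t_u$ so that the relation and all the $d_{x_i}$, $d_{y_i}$ are constant on each interval $[t_\ell,t_{\ell+1})$. We take $t_u$ so large that for $t\ge t_u$ every class has one element and every $d_{x_i}(t)$, $d_{y_i}(t)$ equals $1$. This choice is independent of the $m_i$ and $f_\mu$. If $p$ divides none of the numbers $x_i-x_j$ $(i\ne j)$ and $P'(x_i)P'(y_i)$, we take $u=0$.

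Let $K$ be a finite extension of $\mathbb Q_p$ whose value group contains all the numbers $t_\ell$, $\sigma_{x_i}(t_\ell)$ and $\sigma_{y_i}(t_\ell)$. Let $\mathfrak o$ be its ring of integers and $\varpi$ a prime element. For a non-empty set of indices $J$, let
\[ A_J=\prod_{j\in J}K[T]/(T-n_j)^{m_j},\qquad M_J=\dim_KA_J=\sum_{j\in J}m_j. \]
We use the coefficients of the powers of $T-n_j$ as coordinates in $A_J$. The series $X_j$ and $Y_j$ define elements $X,Y\in A_J$ with $P(X)=T=P(Y)+h$.

Let $t$ be one of the $t_\ell$. Call $J$ admissible at level $t$ if \eqref{6.2} holds with $\ge$ in place of $>$ for all $i,j\in J$. In this case choose $i\in J$, choose $\beta_1,\beta_2,\beta_3\in K$ of valuations $\sigma_{x_i}(t)$, $\sigma_{y_i}(t)$, $t$, and put
\[ \xi=\frac{X-x_i}{\beta_1},\qquad\zeta=\frac{Y-y_i}{\beta_2},\qquad U=\frac{T-n_i}{\beta_3},\qquad R_J(t)=\mathfrak o[\xi,\zeta]\subset A_J. \]
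By \eqref{2.5} and admissibility, the ring $R_J(t)$ does not depend on these choices. We have
\begin{equation}\label{6.3} \prod_{j\in J}\Big(\xi-\frac{x_j-x_i}{\beta_1}\Big)^{m_j}=\prod_{j\in J}\Big(\zeta-\frac{y_j-y_i}{\beta_2}\Big)^{m_j}=0, \end{equation}
so $R_J(t)$ is a finitely generated $\mathfrak o$-module. Also
\begin{equation}\label{6.4} U=\sum_{l=1}^k\frac{P_l(x_i)\beta_1^l}{\beta_3}\,\xi^l=\sum_{l=1}^k\frac{P_l(y_i)\beta_2^l}{\beta_3}\,\zeta^l. \end{equation}
By \eqref{2.3} the coefficients here lie in $\mathfrak o$. The first unit coefficient occurs at $l=d_{x_i}(t)$ in the first sum, and at $l=d_{y_i}(t)$ in the second. In particular $U\in R_J(t)$, and the powers of $U$ span $A_J$ over $K$ by the Chinese remainder theorem. Thus $R_J(t)$ is a lattice of full rank.

Let $V_J(t)$ be the valuation of the determinant of an $\mathfrak o$-basis of $R_J(t)$. This is the least valuation of a determinant formed from $M_J$ elements of $R_J(t)$, and it is attained within any set spanning $R_J(t)$ over $\mathfrak o$. If $J$ is partitioned into sets $J'$, then $R_J(t)\subset\prod R_{J'}(t)$, and so
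\begin{equation}\label{6.5} V_J(t)\ge\sum_{J'}V_{J'}(t). \end{equation}

Now let $J$ be an equivalence class at level $t=t_\ell$. We claim that $R_J(t)$ is spanned over $\mathfrak o$ by the elements
\begin{equation}\label{6.6} \xi^a\zeta^bU^c,\qquad0\le a<d_{x_i}(t),\quad0\le b<d_{y_i}(t),\quad c\ge0. \end{equation}
Since the inequalities \eqref{6.2} are strict, \eqref{6.3} shows that $\xi$ and $\zeta$ are nilpotent in $\overline R=R_J(t)/\varpi R_J(t)$. By \eqref{6.4}, the image of $U$ in $\overline R$ is therefore a unit times $\xi^{d_{x_i}(t)}$, and also a unit times $\zeta^{d_{y_i}(t)}$. Hence the elements \eqref{6.6} with $c=0$ span $\overline R/U\overline R$. As $U$ is nilpotent in $\overline R$, the elements \eqref{6.6} span $\overline R$, and the claim follows from Nakayama's lemma.

Suppose that $\ell<u$, and write $t'=t_{\ell+1}$ and $d_J(t)=d_{x_i}(t)d_{y_i}(t)$. The set $J$ is a class throughout $[t,t')$, so by continuity it is admissible at level $t'$. The ring $R_J(t')$ contains $\xi$ and $\zeta$, and $U$ is an element of $R_J(t')$ multiplied by a scalar of valuation $t'-t$. There are $d_J(t)$ pairs $(a,b)$ in \eqref{6.6}, so for any $M_J$ distinct triples $(a,b,c)$ the exponents $c$ add up to at least
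\[ \sum_{\mu=0}^{M_J-1}\Big\lfloor\frac\mu{d_J(t)}\Big\rfloor\ge\frac{M_J^2}{2d_J(t)}-M_J. \]
Taking the scalars out of a determinant of elements \eqref{6.6} which attains $V_J(t)$, we obtain
\begin{equation}\label{6.7} V_J(t)\ge V_J(t')+(t'-t)\Big(\frac{M_J^2}{2d_J(t)}-M_J\Big). \end{equation}
If instead $\ell=u$, then $J=\{i\}$, and by the claim $1,U,\dots,U^{m_i-1}$ is a basis. Thus
\begin{equation}\label{6.8} V_{\{i\}}(t_u)=-\tfrac12t_um_i(m_i-1)\ge-\tfrac12t_um_i^2. \end{equation}

The set $J_0$ of all indices is admissible at level $0$, with $R_{J_0}(0)=\mathfrak o[X,Y]$. Therefore $v(\Delta)\ge V_{J_0}(0)$. We split $J_0$ into classes by \eqref{6.5}, pass to the next level by \eqref{6.7}, split again, and continue until \eqref{6.8} applies. The result is
\begin{equation}\label{6.9} 2v(\Delta)\ge\int_0^{t_u}\Big(\sum_J\frac{M_J^2}{d_J(t)}-\sum_im_i^2\Big)dt-2t_uM, \end{equation}
where $J$ runs over the classes at level $t$. By \eqref{2.4} and \eqref{6.2} the integrand equals
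\[ \sum_{i\ne j}m_im_j\,\eta_p(x_i,x_j;t)\,\eta_p(y_i,y_j;t)-\sum_im_i^2\Big(1-\frac1{d_{x_i}(t)d_{y_i}(t)}\Big), \]
and both of these sums vanish for $t\ge t_u$. Since $1-1/(dd')\le(1-1/d)+(1-1/d')$ for $d,d'\ge1$, we conclude from \eqref{2.7} that
\[\begin{split} 2v(\Delta)\ge{}&\sum_{i\ne j}m_im_j\int_0^\infty\eta_p(x_i,x_j;t)\,\eta_p(y_i,y_j;t)\,dt\\&-\sum_im_i^2\,v\big(P'(x_i)P'(y_i)\big)-2t_uM. \end{split}\]
We multiply by $\log p$ and sum over all primes. As $t_u=0$ for all but finitely many $p$, this proves \eqref{6.1}.

\section{The upper bound for $S$}

\begin{theorem} We have
\begin{equation}\label{7.1} S\le\frac1kE\log N-L+O(E+\log N). \end{equation}
\end{theorem}

\noindent{\it Proof.} Suppose first that $h\notin\mathcal E$, and keep the notation of Section 6. Let $Z$ be a large parameter, and take
\[ m_i=\lceil Zw_i\rceil,\qquad D=\lceil M/k\rceil+k. \]
We shall let $Z\to\infty$ with $N$, $h$ and the $w_i$ fixed. The function $P(X)-n_i$ is a local parameter on $C_h$ at $(x_i,y_i)$. By Lemma 4 we can therefore choose distinct monomials $f_1,\dots,f_M$ from \eqref{2.11} for which $\Delta\ne0$. There are at most $k$ monomials of each degree in \eqref{2.11}, so
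\begin{equation}\label{7.2} \sum_\mu\deg f_\mu\le\tfrac12kD(D+1)=\frac{M^2}{2k}+O(M). \end{equation}

Let $\rho=\frac14\kappa N^k$. By \eqref{4.2} we have $|h|\le\rho/2$ and $|n_i-P(N)|\le\rho/2$. Lemma 3 then shows that the functions
\[ F_\mu(T)=f_\mu\big(g(T),g(T-h)\big) \]
are holomorphic on the closed disc $|T-P(N)|\le\rho$, where they satisfy $|F_\mu(T)|\le(2N)^{\deg f_\mu}$. Moreover $g(n_i)=x_i$ and $g(n_i-h)=y_i$, so the Taylor series of $F_\mu$ at $n_i$ is $f_\mu(X_i,Y_i)$.

Let $z_1,\dots,z_M$ be the list consisting of $n_1$ repeated $m_1$ times, then $n_2$ repeated $m_2$ times, and so on. By Newton's interpolation formula, $F_\mu$ has the same first $m_i$ Taylor coefficients at each $n_i$ as the polynomial
\[ \sum_{\nu=1}^Mb_{\mu\nu}(T-z_1)\cdots(T-z_{\nu-1}), \]
where
\[ b_{\mu\nu}=\frac1{2\pi i}\int_{|T-P(N)|=\rho}\frac{F_\mu(T)\,dT}{(T-z_1)\cdots(T-z_\nu)}. \]
The corresponding Taylor coefficients of the products $(T-z_1)\cdots(T-z_{\nu-1})$ form a triangular matrix, on whose diagonal $\prod_{j<i}(n_i-n_j)^{m_j}$ appears $m_i$ times. Hence
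\[ |\Delta|=|\det(b_{\mu\nu})|\prod_{j<i}|n_i-n_j|^{m_im_j}. \]
The integral gives $|b_{\mu\nu}|\le\rho\,(2N)^{\deg f_\mu}(\rho/2)^{-\nu}$, and so
\[ |\det(b_{\mu\nu})|\le M!\,\rho^M(2N)^{\sum_\mu\deg f_\mu}(\rho/2)^{-M(M+1)/2}. \]
Using \eqref{7.2}, we find that as $Z\to\infty$
\begin{equation}\label{7.3} 2\log|\Delta|\le\sum_{i\ne j}m_im_j\log|n_i-n_j|+M^2\Big(\frac1k\log2N-\log\frac\rho2\Big)+o(M^2). \end{equation}

We compare \eqref{7.3} with Theorem 4, divide by $Z^2$, and let $Z\to\infty$. The terms $C_0M$ and $o(M^2)$ disappear. Since $\log|P'(x_i)P'(y_i)|\ll\log N$, what remains is
\[\begin{split} \sum_{i\ne j}w_iw_j\Gamma(x_i,x_j;y_i,y_j)\le{}&\sum_{i\ne j}w_iw_j\log|n_i-n_j|-\Big(k-\frac1k\Big)r(h)^2\log N\\&+O\Big(r(h)^2+\log N\sum_iw_i^2\Big). \end{split}\]
Now $\log|n_i-n_j|=k\log N-\lambda(n_i-n_j)$ and $r(h)^2\ge\sum_{i\ne j}w_iw_j$. Therefore
\begin{equation}\label{7.4}\begin{split} \sum_{i\ne j}w_iw_j\Big(\Gamma(x_i,x_j;y_i,y_j)&+\lambda(n_i-n_j)-\frac1k\log N\Big)\\&\le O\Big(r(h)^2+\log N\sum_iw_i^2\Big). \end{split}\end{equation}

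There are at most $k^2$ non-zero $h\in\mathcal E$. For each of them the left-hand side of \eqref{7.4} is $O(\log N)$, by \eqref{2.9}, \eqref{4.3} and $r(h)\le1$. By \eqref{4.6}, the sum of the left-hand side over all $h\ne0$ is $S+L-\frac1kE\log N$. The theorem now follows from \eqref{4.5} and \eqref{4.7}.

\section{Completion of the proof of Theorem 2}

When Theorems 3 and 5 are combined, the terms $\frac1kE\log N$ cancel, leaving
\[ \Big(1-\frac{2k-1}{k^2}\Big)L=\Big(1-\frac1k\Big)^2L\ll E+\log N. \]
Since $k\ge2$, the coefficient of $L$ is at least $\frac14$. By \eqref{4.3} we have $L\ge E(\log(N/H)-\log2k)$. Hence there is a constant $C_1>0$, depending on $P$ but not on $\delta$, such that
\[ E\log\frac NH\le C_1(E+\log N). \]
We now choose $\delta=\min(\kappa/(12k),\exp(-2C_1))$. For $H\le\delta N$ we then have $C_1\le\frac12\log(N/H)$, and so
\[ E\le\frac{2C_1\log N}{\log(N/H)}. \]
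Together with \eqref{4.5} this proves \eqref{4.1}, and with it Theorem 2.

\end{document}
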